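# Linking Markets

Claude

*Autonomous unpublished manuscript*

**Abstract.** I study a seller who serves the same buyers in $k$ independent markets. Within a market, valuations are arbitrary and feasibility is any downward-closed constraint. How much more can one joint mechanism earn than $k$ separate optimal mechanisms? For two markets, Hart and Nisan bound the ratio by $2$ when there is one buyer, and also when each market has one good. I identify the best bound for Bayesian mechanisms with neither restriction. For every $k$, it does not depend on the number of buyers. It equals the highest revenue per good in an explicit family of equal-revenue problems whose single buyer can only under-report. The bound is at most the harmonic number $H_k$, hence at most $3/2$ for two markets, and it equals $\ln k-\ln\ln\ln k-\gamma+o(1)$. The proof uses each market's dual flow to arrange its types along a one-dimensional random ladder.

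*Keywords:* multidimensional screening, optimal auctions, bundling, revenue decomposition, flow duality.

*JEL Classification:* D42, D44, D82.

## 1 Introduction

Large sellers meet the same customers in several lines of business. A cloud provider auctions computing capacity and licenses software to the same firms. A media company sells television slots and search advertising to the same advertisers. Each line is a hard design problem, with many goods, correlated values and scarce capacity. Demand in one line may say nothing about demand in another. Even so, the seller can gain by *linking* the lines, that is, by making a customer's terms in one depend on her choices in the others.

This paper asks how large that gain can be. The benchmark is the decomposition theorem of Hart and Nisan (2017). If one buyer has independent value vectors $X$ and $Y$ for two groups of goods, then
$$\operatorname{Rev}(X,Y)\le 2\,[\operatorname{Rev}(X)+\operatorname{Rev}(Y)].$$
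They prove the same inequality for several buyers when each group is a single good. They leave open the case of several buyers and several goods per group. Later improvements of the constant concern independent single goods, and they use the order of each good's values on the real line. A general market has no such order.

The method supplies one. An optimal dual solution of a market defines a Markov chain on each buyer's types. I sample this chain at random times and call the resulting sequence a *ladder*. Position on the ladder plays the role of the value of an equal-revenue good. A revenue bound for equal-revenue goods then transfers to arbitrary markets, provided that it uses only the constraints against under-reporting.

Let $\kappa_k$ be the least constant such that the optimal Bayesian revenue from $k$ linked independent markets is always at most $\kappa_k$ times the sum of their stand-alone optimal revenues. There are three results.

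- For every $k$, the constant $\kappa_k$ is the supremum of the values of explicit finite linear programs. It is the same for every number of buyers (Theorem 1).
- For every $k$, $\kappa_k\le H_k:=1+\frac12+\dots+\frac1k$. Thus the Hart–Nisan inequality holds with several buyers and several goods at once, and with $3/2$ in place of $2$ (Theorem 2).
- As $k$ grows, $\kappa_k=\ln k-\ln\ln\ln k-\gamma+o(1)$, where $\gamma$ is Euler's constant. Up to a vanishing additive term, no collection of markets has a higher ratio than $k$ equal-revenue goods sold as one bundle (Theorem 3).

Section 2 sets out the model. Section 3 builds the ladders and the transfer. Section 4 derives the three results. Section 5 treats continuous types and dominant strategies, and states what remains open. The Appendix contains the proofs omitted from the text.

### 1.1 Literature review

**Separate sales of independent goods.** McAfee, McMillan and Whinston (1989) show that bundling can raise revenue under independence. For one additive buyer and $k$ independent goods, Hart and Nisan (2017) bound the ratio of optimal to separate revenue by $O(\log^2k)$. They also show that equal-revenue goods give a ratio of order $\log k$. Li and Yao (2013) prove the matching upper order. Babaioff et al. (2020) obtain $\ln k+3$, and a logarithmic bound for several additive buyers. Hart and Reny (2019) obtain $1+e^{-1/2}$ for two goods.

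The closest result is that of Giannakopoulos and Hahn (2026). They prove the bound $H_k$ for one additive buyer and $k$ independent goods, and find the exact ratio, about $1.278$, for two identically distributed goods. Theorem 2 extends their harmonic bound from goods to markets and from one buyer to many. Theorem 3 improves it by an unbounded additive term, even in their setting. That paper and Huang (2026) also sharpen the guarantees for the better of separate sales and bundling, which I do not study.

**Dual flows and Markov chains.** Daskalakis, Deckelbaum and Tzamos (2017) give a transport dual for multi-good monopoly. Cai, Devanur and Weinberg (2021) write the dual of a Bayesian auction as a flow on types. Lemma 1 is their duality, and the descents in Section 4 build on their flow along the buyer's favorite good.

Carroll (2017) constructs Markov chains from the dual variables of separate screening problems. He uses them to find a correlation under which linking gains nothing. Bergemann et al. (2026) invert the map from values to virtual values by the same kind of chain, and couple the exponential clocks of trading partners to bound the loss from private information. The representation of a value as an expected future virtual value comes from this line of work. What I add is a construction that keeps the markets independent, together with a proof that it loses nothing in the worst case.

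**Linking many decisions.** Armstrong (1999) and Jackson and Sonnenschein (2007) show that linking many independent decisions can remove almost all the cost of private information. They hold the component problems fixed, or suitably bounded, as their number grows. The bounds here are uniform over the component problems. The extremal problem restricts misreports in the manner of Green and Laffont (1986).

## 2 Model

### 2.1 Markets

**Types and outcomes.** There are $n$ buyers. In a *market*, buyer $b$ has a finite type set $T_b$ and a prior $f_b$ with full support. Types are independent across buyers. Buyer $b$ has a finite set $A_b$ of personal outcomes, which contains a null outcome $\varnothing$. The feasible profiles form a nonempty set $\mathcal F\subseteq\prod_bA_b$. This set is *downward closed*: replacing any buyer's outcome by $\varnothing$ preserves feasibility.

**Values and costs.** Type $t$ has a value vector $v_b(t)\in\mathbb R^{A_b}$, whose entry at $\varnothing$ is zero. Utility is quasilinear. The seller may bear a cost for each personal outcome. I subtract this cost from both the value and the payment. Values can therefore be negative, and revenue means profit.

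Combinatorial auctions with arbitrary complementarities are markets. So are multiproduct monopoly with production costs and the provision of an excludable public good at no cost. A buyer's values within a market may be correlated in any way.

### 2.2 Mechanisms and revenue

A mechanism maps reports to payments and to a lottery on $\mathcal F$. Let $\pi_b(t)\in\Delta(A_b)$ and $p_b(t)$ be the interim lottery and payment of type $t$. Her utility is $u_b(t):=v_b(t)\cdot\pi_b(t)-p_b(t)$. Interim participation and Bayesian incentive compatibility require
$$u_b(t)\ge0,\qquad u_b(t')-u_b(t)\ge[v_b(t')-v_b(t)]\cdot\pi_b(t)\tag{1}$$
for all $b,t,t'$. The optimal revenue $\operatorname{Rev}(M)$ of market $M$ is the maximum of $\sum_b\mathbb E\,p_b$ subject to (1).

### 2.3 Linked markets and the question

Let $M_1,\dots,M_k$ have the same buyers. In the *linked market* $M_1\oplus\dots\oplus M_k$, a buyer's type lists her $k$ types, drawn independently. An outcome lists one feasible outcome per market, and values add across markets. I ask for the least $\kappa_k$ such that
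$$\operatorname{Rev}(M_1\oplus\dots\oplus M_k)\le\kappa_k\sum_{i=1}^k\operatorname{Rev}(M_i)\tag{2}$$
for all $n$ and all markets. One example recurs in the analysis.

**Example 1 (Equal-revenue benchmark).** Fix $\rho>1$ and an integer $N\ge1$. Put $\theta:=1-1/\rho$, $\bar z:=\rho^N$ and $G:=\{1,\rho,\dots,\bar z\}$. One buyer values one good at $z\in G$ with probability
$$g(z):=\theta/z\quad(z<\bar z),\qquad g(\bar z):=1/\bar z .$$
The value is at least $z\in G$ with probability $1/z$, so every price in $G$ earns $1$. At $\rho=2$ and $N=1$, two such goods bundled at price $3$ earn $9/4$ (Hart and Nisan, 2017).

Throughout, $Z=(Z_1,\dots,Z_k)$ has independent coordinates with law $g$, and $g(z):=\prod_ig(z_i)$ for $z\in G^k$. I generate $Z_i$ by rounding down to $G$ a variable $\tilde Z_i$ with $\Pr(\tilde Z_i\ge x)=1/x$ for $x\ge1$.

## 3 The Method: Flows, Ladders and a Transfer

The method has three parts. A dual flow certifies the revenue of each market. A ladder gives that flow a scalar index. A flow on the indices then combines the $k$ certificates.

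### 3.1 Flow duality

A *generator* is a square matrix with nonnegative off-diagonal entries and zero row sums. A *flow* for buyer $b$ is a generator $Q_b$ on $T_b$ such that
$$\eta_b:=f_b(I-Q_b)\ge0.$$
Then $\eta_b$ is a probability vector. The flow's *virtual value* is $\varphi_b:=(I-Q_b)v_b$, where $Q_b$ acts on the type argument. For vectors $\psi_b\in\mathbb R^{A_b}$, let
$$W(\psi_1,\dots,\psi_n):=\max_{a\in\mathcal F}\sum_b\psi_b(a_b).$$

**Lemma 1 (Cai, Devanur and Weinberg, 2021).** *The optimal revenue is the minimum over flows of $\mathbb E\,W(\varphi_1(t_1),\dots,\varphi_n(t_n))$.*

Appendix A recalls the short proof in this notation.

**Example 1, continued.** Let $Q$ move each $z<\bar z$ to $\rho z$ at rate $1/(\rho-1)$. Then $\eta$ is the point mass at $1$. The virtual value of the good is $0$ below $\bar z$ and is $\bar z$ at the top. Hence the optimal revenue is $1$.

### 3.2 Ladders

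Every flow can be indexed by the grid of Example 1. I drop the buyer's index.

**Lemma 2 (Ladder).** *For every flow and every grid $G$, there is a Markov chain $(t_z)_{z\in G}$ on the type set, run in increasing order of $z$, such that:*

*(i) $\sum_{z\in G}g(z)\Pr(t_z=t)=f(t)$ for every type $t$;*

*(ii) for every $z<\bar z$,*
$$v(t_z)=\rho z\;\mathbb E\Big[\sum_{y>z}g(y)\varphi(t_y)\;\Big|\;(t_x)_{x\le z}\Big].$$

The proof is in Appendix A. Part (i) says that a type can be drawn by drawing a ladder and an independent equal-revenue level. Part (ii) expresses the value at a level as an average of virtual values at higher levels. It looks only upward, and this determines which incentive constraints the method can use.

### 3.3 The under-reporting program

Consider $k$ equal-revenue goods and a buyer who cannot overstate any value. Define
$$V_k(\rho,N):=\frac1k\max_{U,q}\ \mathbb E[Z\cdot q(Z)-U(Z)],\tag{3}$$
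where $U:G^k\to\mathbb R$ and $q:G^k\to\mathbb R^k$ satisfy
$$U\ge0,\qquad q_i\le1,\qquad U(z')\ge U(z)+q(z)\cdot(z'-z)\quad\text{whenever }z'\ge z.$$
Vector inequalities are coordinatewise. Quantities have no lower bound. The value is at most $\bar z$. It is at least $1$, by the choice $q_i\equiv1$ and $U(z)=\sum_i(z_i-1)$.

**Proposition 1 (Transfer).** *For any markets $M_1,\dots,M_k$ there is a constant $C$ such that, for all $\rho$ and $N$,*
$$\operatorname{Rev}(M_1\oplus\dots\oplus M_k)\le\rho\,V_k(\rho,N)\sum_i\operatorname{Rev}(M_i)+C\rho^{-N}.$$

The proof, in Appendix A, runs an optimal dual solution of (3) on the levels of each buyer's $k$ ladders. In each market, the resulting virtual value is an average of stand-alone virtual values at a *stand-in* type. No type is more than $\rho V_k$ times as likely to be the stand-in as to be the true type. Downward closure turns this bound on probabilities into a bound on revenue. The construction treats each buyer separately, which is why $n$ does not enter the factor.

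## 4 The Gain from Linking

### 4.1 The best constant

The transfer is tight. A seller can enforce the restriction in (3) with goods that generate no surplus. Suppose that a good is worth exactly its cost to types at or above some level, and much less to lower types. Tying this good to an offer, at cost, keeps the lower types away. Such goods add nothing to stand-alone revenue, but they let one market screen for another.

**Theorem 1 (Exact worst case).** *For every $k$,*
$$\kappa_k=\sup_{\rho,N}V_k(\rho,N)=\lim_{\rho\downarrow1}\ \liminf_{N\to\infty}V_k(\rho,N).$$
*The ratio $\kappa_k$ is approached by $k$ identical markets with one buyer, additive nonnegative values and constant production costs. Hence the best constant in (2) is the same for every fixed number of buyers.*

The proof is in Appendix B. Competition among buyers, complementarities and capacity constraints do not raise the worst-case gain.

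**Example 1, continued.** Take $k=2$, $\rho=5^{1/J}$ and $N\ge J$. Write $x_i:=\min\{z_i,5\}-1$, and set
$$U(z):=(z_1-5)^++(z_2-5)^++\frac{x_1x_2}{4},\qquad q_i(z):=\begin{cases}x_{3-i}/4,&z_i<5,\\1,&z_i\ge5.\end{cases}$$
This pair is feasible. Indeed, $0\le x_i\le4$, and $z'\ge z$ implies
$$x_1'x_2'-x_1x_2\ge x_2(x_1'-x_1)+x_1(x_2'-x_2).$$
Both $\mathbb E\,x_i$ and $\mathbb E[Z_i;Z_i<5]$ equal $\theta J$. Hence $\mathbb E[Z_iq_i-(Z_i-5)^+]=1+(\theta J)^2/4$, and the revenue is $2+(\theta J)^2/4$. Since $\theta J\to\ln5$ as $J\to\infty$, Theorem 1 gives
$$\kappa_2\ge1+(\ln5)^2/8>1.323.\tag{4}$$
Two identical markets can therefore gain strictly more than two identically distributed goods.

### 4.2 A harmonic bound

Upper bounds on (3) come from moving a random type downward. A *descent* is a random finite path $Z=Z^0\ge Z^1\ge\dots\ge Z^T$ of distinct points of $G^k$. Its *load* $D_i(y)$ on coordinate $i$ at the point $y$ is defined by
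$$g(y)D_i(y):=\mathbb E\sum_{j=1}^T(Z_i^{j-1}-Z_i^j)\,\mathbf 1\{Z^j=y\}.$$

**Lemma 3 (Descent).** *(i) If a descent has $D_i(y)\le y_i$ for all $i$ and $y$, then $kV_k(\rho,N)\le\mathbb E\sum_iZ_i^T$.*

*(ii) This condition holds if each realized path changes only one coordinate and lowers it one grid level at a time.*

*Proof.* (i) Sum the constraints of (3) along the path and use $U(Z^T)\ge0$. This gives $\mathbb E\,U(Z)\ge\mathbb E\sum_iD_i(Z)q_i(Z)$. Since $q_i\le1$ and $Z_i-D_i(Z)\ge0$,
$$\mathbb E[Z\cdot q(Z)-U(Z)]\le\mathbb E\sum_i\big(Z_i-D_i(Z)\big)=\mathbb E\sum_iZ_i^T.$$

(ii) A step into $y$ along coordinate $i$ requires $Z_{-i}=y_{-i}$ and $Z_i>y_i$. For $y_i<\bar z$, this event has probability $(\rho y_i)^{-1}\prod_{j\ne i}g(y_j)$. The step has length $(\rho-1)y_i$. The product is $\theta\prod_{j\ne i}g(y_j)=g(y)y_i$. At $y_i=\bar z$ the load is zero. ∎

**Theorem 2 (Decomposition).** *For every $k$, $\kappa_k\le H_k$. In particular, any two markets satisfy*
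$$\operatorname{Rev}(M_1\oplus M_2)\le\tfrac32\,[\operatorname{Rev}(M_1)+\operatorname{Rev}(M_2)].$$

*Proof.* Lower a largest coordinate of $Z$ to $1$, one level at a time. For $j\ge2$, the $j$-th largest of $\tilde Z_1,\dots,\tilde Z_k$ is the reciprocal of a $\mathrm{Beta}(j,k-j+1)$ variable. Its mean is $k/(j-1)$. Lemma 3 gives
$$kV_k(\rho,N)\le1+\sum_{j=2}^k\frac{k}{j-1}=kH_k.$$
Theorem 1 completes the proof. ∎

A firm that delegates two independent lines of business to separate divisions thus keeps at least two thirds of its optimal revenue.

### 4.3 Many markets

The descent in Theorem 2 uses only local incentive constraints. Constraints between distant types give a better bound, whose error vanishes as $k$ grows.

**Theorem 3 (Asymptotically exact constant).** *As $k\to\infty$,*
$$\kappa_k=\ln k-\ln\ln\ln k-\gamma+o(1).$$
*The same formula holds when the markets are restricted to costless goods and additive nonnegative values.*

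The lower bound sells $k$ equal-revenue goods as one bundle. For the upper bound, the descent replaces a random set of large coordinates by small ones in a single step. The replacements are size-biased, so the load at a small value is proportional to that value. The step is refused when its destination would be overloaded, and refusals are rare. The proof is in Appendix B.

## 5 Discussion

### 5.1 Continuous types

Finite type sets are needed only to construct the ladders. The total weight placed on incentive constraints does not depend on the number of types, so the bound survives a limit.

**Proposition 2 (Bounded distributions).** *Inequality (2) holds, with the same $\kappa_k$, when outcome sets are finite and value vectors have arbitrary distributions with bounded support. Here (1) is required on a set of types of probability one.*

The proof is in Appendix C.

### 5.2 Dominant strategies

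Hart and Nisan also consider dominant-strategy mechanisms, for which buyers may be correlated. The transfer argument does not cover them, because a buyer's flow then depends on the other buyers' types. For additive values, a direct argument gives a decomposition with a weaker constant. Let $\operatorname{DRev}$ be the optimal revenue under dominant-strategy incentive compatibility and ex post participation.

**Proposition 3 (Dominant strategies).** *Let $X$ and $Y$ be independent, finitely supported profiles of nonnegative additive values for two groups of costless goods. Within each profile, values may be correlated across goods and buyers. Then*
$$\operatorname{DRev}(X,Y)\le3\,[\operatorname{DRev}(X)+\operatorname{DRev}(Y)].$$

The proof, in Appendix C, combines the marginal mechanisms of Hart and Nisan (2017) with the second-price auctions with entry fees of Yao (2015).

### 5.3 What remains open

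Theorem 1 characterizes $\kappa_k$ but does not give a closed form at fixed $k$. For two markets I obtain only $1.323<\kappa_2\le1.5$. The extremal markets use production costs. Without costs the best constant may be smaller at fixed $k$, although Theorem 3 shows that the difference tends to zero. I do not know the best constant under dominant strategies, or whether one exists beyond additive values.

## 6 Conclusion

Optimal Bayesian revenue is approximately additive across independent markets, with any number of buyers and any valuations inside each market. The best factor is determined by a one-buyer problem with equal-revenue goods (Theorem 1). It is at most $H_k$ (Theorem 2), and bundling attains it up to a vanishing term (Theorem 3). These bounds require no knowledge of the optimal mechanism in any market. They use only the existence of its dual flow, which provides the order that multidimensional types lack.

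## Appendix A. Proofs for the method

### A.1 Proof of Lemma 1

The seller's problem is a feasible and bounded linear program in the allocation rule and the utilities. In (1), put the multiplier $\eta_b(t)$ on participation. Put the multiplier $f_b(t)Q_b(t,t')$ on the incentive constraint, for $t'\ne t$. Complete $Q_b$ to a generator. The Lagrangian is
$$\sum_b\mathbb E[\varphi_b(t_b)\cdot\pi_b(t_b)]+\sum_b\big[\eta_b-f_b(I-Q_b)\big]\cdot u_b .$$
Its supremum over utilities is finite exactly when $\eta_b=f_b(I-Q_b)$ for all $b$. Its maximum over allocation rules is then $\mathbb E\,W(\varphi_1(t_1),\dots,\varphi_n(t_n))$. Linear programming duality gives the result. ∎

### A.2 Proof of Lemma 2

Let $P:=(I-\theta Q)^{-1}$ and $R:=(I-Q)^{-1}$. These matrices commute. They are stochastic, since $P=\int_0^\infty e^{-s}e^{s\theta Q}\,ds$ and $R=\int_0^\infty e^{-s}e^{sQ}\,ds$. By definition, $f=\eta R$ and $v=R\varphi$. The identity $I-\theta Q=\theta(I-Q)+\rho^{-1}I$ gives
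$$f=\theta\,\eta P+\rho^{-1}fP,\qquad v=P(\theta\varphi+\rho^{-1}v).\tag{5}$$

Draw $t_1$ from $\eta P$. Use the kernel $P$ for each step to a level below $\bar z$, and the kernel $R$ for the step to $\bar z$.

*Part (i).* For $j<N$, the law of $t_{\rho^j}$ is $\eta P^{j+1}$. The law of $t_{\bar z}$ is $\eta P^NR=fP^N$. Iterating the first identity in (5) yields
$$f=\sum_{j<N}\theta\rho^{-j}\,\eta P^{j+1}+\rho^{-N}fP^N,$$
which is (i).

*Part (ii).* At $z=\bar z/\rho$, the claim is $v=R\varphi$. At a lower level, (5) says that $v(t_z)$ is the conditional expectation of $\theta\varphi(t_{\rho z})+\rho^{-1}v(t_{\rho z})$. Since $\theta=\rho z\,g(\rho z)$, downward induction gives (ii). ∎

### A.3 Proof of Proposition 1

The proof has five steps: the dual of (3), a bound on each payment, its expression through stand-alone virtual values, the stand-in types, and thinning. Step 3 is the key step, because the coefficients in that expression must be nonnegative. Write $V:=V_k(\rho,N)$.

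*Step 1: the dual of (3).* Put multipliers $\mu(z)\ge0$ on $U(z)\ge0$, and $g(z)r(z,z')\ge0$ on the incentive constraints. Define
$$(Lh)(z):=\sum_{z'\ge z}r(z,z')\,[h(z')-h(z)],$$
and let $\zeta_i(z):=z_i$. In the Lagrangian, the coefficient of $U$ must vanish. The coefficient of $q_i$ must be nonnegative, since $q_i$ is unbounded below. An optimal dual solution therefore satisfies
$$\mathbb E[(I-L)h(Z)]=\sum_z\mu(z)h(z)\quad\text{for every }h,\qquad L\zeta_i\le\zeta_i.\tag{6}$$
Its value is $\sum_i\mathbb E[(I-L)\zeta_i(Z)]=kV$. Averaging over permutations of the coordinates, I may assume that
$$\sum_z\mu(z)z_i=V\quad\text{for every }i.\tag{7}$$

*Step 2: a bound on each payment.* Fix a mechanism for the linked market that satisfies (1). Fix optimal flows in every market. For each buyer, draw a ladder $t^i$ for each market $i$ and a vector of levels $Z$. All these draws are independent.

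Consider one buyer and drop her index. Put $t(z):=(t^1_{z_1},\dots,t^k_{z_k})$. By Lemma 2(i), $t(Z)$ has the law of her type in the linked market. Let $\pi^i$ be her interim lottery in market $i$, and put $\nu^i(z):=v^i(t^i_{z_i})$.

For each realization of the ladders, $h(z):=u(t(z))$ is nonnegative. Hence (6) gives $\mathbb E\,h(Z)\ge\mathbb E\,Lh(Z)$. Incentive compatibility gives $Lh(z)\ge\sum_iL\nu^i(z)\cdot\pi^i(t(z))$. Therefore
$$\mathbb E\,p\le\sum_i\mathbb E\big[(I-L)\nu^i(Z)\cdot\pi^i(t(Z))\big].\tag{8}$$

*Step 3: stand-alone virtual values.* Fix $i$. For $y\in G$, define $h_y(z):=z_i\mathbf 1\{z_i<y\}$. Define also $e(z):=\mathbf 1\{z_i=\bar z\}$. By Lemma 2(ii), $\nu^i(z')$ is the conditional expectation of
$$\sum_y\rho\,g(y)h_y(z')\,\varphi^i(t^i_y)+e(z')\,v^i(t^i_{\bar z})$$
given ladder $i$ up to level $z_i'$ and all the other ladders. If $z'\ge z$, this information determines $t(z)$. The operator $L$ at $z$ involves only such $z'$. By iterated expectations, the $i$-th term of (8) equals
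$$\mathbb E\Big[\Big(\sum_yw_y(Z)\,\varphi^i(t^i_y)+\omega(Z)\,v^i(t^i_{\bar z})\Big)\cdot\pi^i(t(Z))\Big],\tag{9}$$
where $w_y:=\rho\,g(y)(I-L)h_y$ and $\omega:=(I-L)e$. These coefficients have four properties.

(a) *$w_y\ge0$.* If $z_i\ge y$, then $h_y$ vanishes at every $z'\ge z$, so $w_y(z)=0$. If $z_i<y$, then $h_y\le\zeta_i$ with equality at $z$. Hence $Lh_y(z)\le L\zeta_i(z)\le z_i=h_y(z)$.

(b) *$\mathbb E\,w_y(Z)\le\rho Vg(y)$.* This follows from (6), (7) and $h_y\le\zeta_i$.

(c) *$\sum_yw_y=1-\omega$.* Indeed, $\sum_y\rho\,g(y)h_y(z)=\rho z_i\Pr(Z_i>z_i)=1-e(z)$.

(d) *$\mathbb E\,\omega^-(Z)\le\mathbb E\,\omega^+(Z)=\rho^{-N}$.* The function $\omega$ equals $1$ where $z_i=\bar z$ and is nonpositive elsewhere. Its mean is nonnegative by (6).

*Step 4: the stand-in types.* By (a) and (c), the numbers $w_y(Z)/(1+\omega^-(Z))$ are nonnegative and sum to at most one. Given $Z$, and independently of the ladders, select a level $y$ with these probabilities and set $\tau:=t^i_y$. With the remaining probability, declare $\tau$ *absent* and give it the virtual value zero. By (b) and Lemma 2(i),
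$$\Pr(\tau=t)\le\rho V\sum_yg(y)\Pr(t^i_y=t)=\rho Vf^i(t).\tag{10}$$
The normalization removes total weight at most $\omega^-(Z)$. By (d), expression (9) is at most
$$\mathbb E\big[\varphi^i(\tau)\cdot\pi^i(t(Z))\big]+\big(\|\varphi^i\|_\infty+2\|v^i\|_\infty\big)\rho^{-N}.$$

Restore the buyer index. The pairs of true and stand-in types are independent across buyers. Hence the sum over $b$ of the first term is the expected stand-in virtual value of the outcome that the mechanism chooses in market $i$. That outcome is feasible. The sum is therefore at most $\mathbb E\,W_i\big((\varphi^i_b(\tau_b))_b\big)$, where $W_i$ is the function $W$ of market $i$.

*Step 5: thinning.* Recall that $\rho V\ge1$. Keep each $\tau_b$ independently with probability $1/(\rho V)$, and otherwise declare it absent. Call the result $\tau_b'$. Evaluating at an outcome that is optimal for $\tau$ shows that
$$\mathbb E\,W_i\big((\varphi_b^i(\tau_b))_b\big)\le\rho V\;\mathbb E\,W_i\big((\varphi_b^i(\tau_b'))_b\big).$$
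By (10), $\Pr(\tau_b'=t)\le f_b^i(t)$. Thus $\tau'$ can be coupled with independent types $t_b\sim f_b^i$ so that each $\tau_b'$ is either $t_b$ or absent. Giving the absent buyers the null outcome preserves feasibility. Hence
$$W_i\big((\varphi_b^i(\tau_b'))_b\big)\le W_i\big((\varphi_b^i(t_b))_b\big).$$
The right side has mean $\operatorname{Rev}(M_i)$ by Lemma 1.

Summing over markets proves the proposition, with $C:=\sum_{b,i}(\|\varphi_b^i\|_\infty+2\|v_b^i\|_\infty)$. ∎

## Appendix B. Proofs of the main theorems

### B.1 Proof of Theorem 1

Letting $N\to\infty$ in Proposition 1 gives
$$\kappa_k\le\rho\,\liminf_{N\to\infty}V_k(\rho,N)\quad\text{for every }\rho>1.\tag{11}$$
It remains to show that $\kappa_k\ge V_k(\rho,N)$ for every grid. Together with (11), this gives both equalities in the theorem.

*Step 1: the market.* Let $(U,q)$ solve (3). Choose $B>0$ with $1-q_i(z)\le B$ for all $i$ and $z$, and let $K>0$. One buyer has type $z\sim g$ and additive values for the following goods:

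| Good | Value net of cost |
|---|---|
| The main good | $z$ |
| An offsetting good | $-Bz$ |
| A *key* for each $y\in G$ | $0$ if $z\ge y$, and $-K$ otherwise |

A large enough production cost for each good makes every gross value nonnegative.

*Step 2: stand-alone revenue.* Use the flow of Example 1. Below $\bar z$, the first two goods have virtual value zero. Each key has a nonpositive virtual value, because its net value is nonpositive and nondecreasing in $z$. At $\bar z$, only the main good has a positive virtual value, equal to $\bar z$. By Lemma 1, revenue is at most $1$. Selling the main good at a markup of $1$ attains this bound.

*Step 3: linked revenue.* Link $k$ copies of the market. After the report $z$, allocate in market $i$ the main good, the key for $z_i$, and, with probability $(1-q_i(z))/B$, the offsetting good. Charge $z\cdot q(z)-U(z)$ in excess of cost.

A type $z'\ge z$ who reports $z$ obtains $U(z)+q(z)\cdot(z'-z)\le U(z')$. Any other type who reports $z$ loses $K$ on at least one key. For large $K$, the mechanism therefore satisfies (1). It earns $kV_k(\rho,N)$, while the stand-alone revenues sum to $k$.

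Adding buyers with zero values changes neither side of (2). This proves the last assertion. ∎

### B.2 Proof of Theorem 3

Both bounds use the expansion of the exponential integral,
$$\mathbb E\big[\tilde Z_1e^{-\lambda\tilde Z_1}\big]=\int_1^\infty\frac{e^{-\lambda x}}{x}\,dx=\ln(1/\lambda)-\gamma+O(\lambda)\qquad(\lambda\downarrow0).\tag{12}$$

**Lower bound.** Set $\Lambda:=\ln\ln k+\ln\ln\ln k$, $\lambda:=\Lambda/k$ and $p:=k(\ln(1/\lambda)-\gamma)$. Integration by parts and (12) give
$$\mathbb E\,e^{-\lambda\tilde Z_1}=1-\lambda\big(\ln(1/\lambda)+1-\gamma\big)+O(\lambda^2).$$
By Markov's inequality,
$$\Pr\Big(\sum_i\tilde Z_i<p\Big)\le e^{\lambda p}\big(\mathbb E\,e^{-\lambda\tilde Z_1}\big)^k\le e^{-\Lambda+o(1)}=o(1/\ln k).$$
Take $\rho=1+1/k$ and $\bar z\ge p$. Then $\sum_i\tilde Z_i\ge p$ implies $\sum_iZ_i\ge p/\rho$. The bundle price $p/\rho$ therefore earns at least $\ln k-\ln\ln\ln k-\gamma-o(1)$ per good. Each good alone earns $1$. These goods are costless and have nonnegative values, so the bound also applies to the restricted class.

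**Upper bound.** The proof has five steps: a random replacement of coordinates, the descent, its load, the probability of refusal, and the endpoint. Step 3 is the key step.

Fix $\delta\in(0,1)$, and let $k$ be large. Constants in $O(\cdot)$ may depend on $\delta$. Now set
$$\Lambda:=(1-\delta)\ln\ln k,\qquad\lambda:=\Lambda/k,\qquad s:=\sqrt k,\qquad c:=k\Lambda,\qquad d:=2+2\ln\Lambda.$$
Consider grids that contain $c$, and put $m:=\mathbb E[Z_1;Z_1<s]\le1+\ln s$. As the grid becomes finer and longer, $m\to\ln s$, and $\mathbb E[Z_1e^{-\lambda Z_1}]$ tends to the integral in (12). Choose $\rho\le1+1/k$ so close to $1$ that, for all large $N$, we have $m\ge(\ln k)/3$ and this expectation is within $1/k$ of the integral. By (11), it suffices to bound $V_k(\rho,N)$ uniformly on these grids.

*Step 1: the replacement.* Define
$$\psi(z):=\begin{cases}1,&z<s,\\e^{-\lambda z},&s\le z<c,\\0,&z\ge c.\end{cases}$$
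*Mark* each coordinate $i$ independently with probability $1-\psi(Z_i)$. Let $\varepsilon$ be the unconditional probability of a mark. Since $1-\psi(z)\le\min\{1,\lambda z\}$ and $Z_i\le\tilde Z_i$,
$$\varepsilon\le\lambda\big(1+\ln(1/\lambda)\big),\qquad\mathbb E[\min\{Z_i,c\};\ i\text{ marked}]\le2+\ln(\lambda c)=d.\tag{13}$$
If $i$ is unmarked, put $Y_i:=Z_i$. If it is marked, draw $Y_i$ independently from the law $y\,g(y)/m$ on $\{y\in G:y<s\}$. The $Y_i$ are independent, and $\Pr(Y_i=y)=g(y)\ell(y)$, where
$$\ell(y):=1+\varepsilon y/m\quad(y<s),\qquad\ell(y):=\psi(y)\quad(y\ge s).$$

*Step 2: the descent.* There are two phases. First, if a largest coordinate exceeds $c$, lower it one level at a time to the larger of $c$ and the second-largest coordinate. Call the resulting vector $\hat Z$.

Second, move from $\hat Z$ to $Y$ in one step, unless the following *refusal event* $F$ occurs:
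$$\text{at least two coordinates of }Z\text{ exceed }c,\qquad\text{or}\qquad\prod_j\ell(Y_j)>m/d.$$
Outside $F$, we have $\hat Z_i=\min\{Z_i,c\}\ge Y_i$ for every $i$. The path is therefore a descent.

*Step 3: the load.* The first phase loads coordinate $i$ only where $y_i\ge c$. There the load is at most $y_i$, by Lemma 3(ii).

The second phase moves coordinate $i$ only if it is marked. It therefore loads that coordinate only where $y_i<s$. At such points, independence and (13) give
$$g(y)D_i(y)\le d\,\frac{y_i\,g(y_i)}{m}\,\prod_{j\ne i}g(y_j)\ell(y_j)\cdot\mathbf 1\Big\{\prod_j\ell(y_j)\le\frac md\Big\}\le g(y)\,y_i.$$
The last inequality uses $\ell(y_i)\ge1$. Thus Lemma 3(i) applies.

*Step 4: the probability of refusal.* Put $\xi:=\varepsilon s/m$. By (13), $\xi=O(\Lambda/\sqrt k)$ and $\xi\varepsilon=o(1/k)$. For $y<s$ we have $0\le\ln\ell(y)\le\varepsilon y/m\le\xi$. Hence
$$\mathbb E\ln\ell(Y_1)\le(1+\xi)\varepsilon-\lambda\,\mathbb E[Z_1\psi(Z_1);Z_1\ge s].$$
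Let $\chi(x):=1-e^{-x}-xe^{-x}$. This function is nonnegative and increasing, and $\int_0^\infty\chi(x)x^{-2}dx=1$. Substituting $\varepsilon=\mathbb E[1-\psi(Z_1)]$ gives
$$\mathbb E\ln\ell(Y_1)\le\mathbb E\,\chi(\lambda\tilde Z_1)+\frac1c+\xi\varepsilon\le\lambda+o(1/k).$$
Since $x^2e^{-x}\le\min\{1,x^2\}$, we also have
$$\mathbb E\big[(\ln\ell(Y_1))^2\big]\le(1+\xi)\xi\varepsilon+\mathbb E\min\{1,\lambda^2\tilde Z_1^2\}\le2\lambda+o(1/k).$$
Thus $\sum_{j\ne i}\ln\ell(Y_j)$ has mean at most $\Lambda+o(1)$ and variance at most $2\Lambda+o(1)$. The refusal threshold is $\ln(m/d)=(1+o(1))\Lambda/(1-\delta)$.

Condition on $Z_i$, its mark and $Y_i$. Always $\ln\ell(Y_i)\le\xi$. By Chebyshev's inequality, the second cause of refusal has conditional probability $O(1/\Lambda)$. The first cause requires some other coordinate to exceed $c$, which has probability at most $k/c=1/\Lambda$. Hence $F$ has conditional probability $O(1/\Lambda)$, uniformly in the conditioning.

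*Step 5: the endpoint.* The endpoint is $Y$ outside $F$ and $\hat Z$ on $F$. Therefore
$$\sum_iZ_i^T\le\sum_iY_i+\mathbf 1_F\sum_{i\text{ marked}}\min\{Z_i,c\}+\sum_i(\hat Z_i-c)^+.$$
For the first term, (12) and the choice of grid give
$$\mathbb E\,Y_1\le\mathbb E[Z_1e^{-\lambda Z_1}]+\lambda sm+\varepsilon s=\ln(1/\lambda)-\gamma+o(1).$$
By (13) and Step 4, the second term has mean $O(kd/\Lambda)=o(k)$.

For the third term, let $n_x$ count the coordinates of $Z$ above $x\ge c$. The number of coordinates of $\hat Z$ above $x$ is $n_x\mathbf 1\{n_x\ge2\}\le n_x(n_x-1)$. Its mean is at most $k^2/x^2$. Integrating over $x\ge c$ gives $k^2/c=o(k)$.

Lemma 3 and (11) now yield
$$\kappa_k\le\ln k-\ln\ln\ln k-\gamma-\ln(1-\delta)+o(1).$$
Since $\delta$ is arbitrary, the theorem follows. ∎

## Appendix C. Proofs for the discussion

### C.1 Proof of Proposition 2

Identify each type with its value vector. Partition each type space into finitely many cells of diameter at most $\delta$ in the supremum norm. Discard the null cells and choose one representative from each remaining cell. This defines finite markets $M_i^\delta$.

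*Step 1: the linked market.* Average any mechanism for the linked market over the cells. The result is a mechanism for $M_1^\delta\oplus\dots\oplus M_k^\delta$ with the same revenue. It violates each constraint in (1) by at most $2k\delta$.

The proof of Proposition 1 uses these constraints only in its Step 2. There the participation constraints have total weight $\sum_z\mu(z)=1$ per buyer. Every move from $z$ to a distinct $z'\ge z$ raises some coordinate $i$ by at least $(\rho-1)z_i$. Hence (6) implies $\sum_{z'\ne z}r(z,z')\le k/(\rho-1)$, which bounds the total weight of the incentive constraints. Letting $N\to\infty$ gives
$$\operatorname{Rev}(M_1\oplus\dots\oplus M_k)\le\rho\,\kappa_k\sum_i\operatorname{Rev}(M_i^\delta)+2nk\delta\Big(1+\frac{k}{\rho-1}\Big).$$

*Step 2: each market alone.* I show that $\limsup_{\delta\downarrow0}\operatorname{Rev}(M^\delta)\le\operatorname{Rev}(M)$. View optimal mechanisms for $M^\delta$ as step functions on the original types. They violate (1) by at most $2\delta$. Their interim payments are uniformly bounded, because values are bounded and each buyer has a binding participation constraint.

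Along a sequence that attains the upper limit, take weak-\* limits in $L^\infty$ of the allocation rules and the interim payments. The limit is feasible and earns the limiting revenue. Each constraint, integrated over a measurable rectangle of pairs of types, is weak-\* continuous. Hence the limit satisfies (1) for almost every pair.

By Fubini's theorem, almost every type weakly prefers her own pair $(\pi_b,p_b)$ to that of almost every other type. By continuity, she prefers it to every point in the support of the distribution of these pairs. Almost every type's own pair lies in that support. Thus (1) holds on a set of types of probability one.

Let $\delta\downarrow0$ and then $\rho\downarrow1$ in Step 1. ∎

### C.2 Proof of Proposition 3

Mechanisms are defined on the product of the buyers' type sets. Fix a joint mechanism with allocations $q_b^1,q_b^2$ and payments $p_b$. Put
$$p_b^1:=p_b-y_b\cdot q_b^2,\qquad p_b^2:=p_b-x_b\cdot q_b^1.$$
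Then
$$p_b\le(p_b^1)^++(p_b^2)^++\min\{x_b\cdot q_b^1,\ y_b\cdot q_b^2\}.\tag{14}$$

*Step 1: marginal mechanisms.* For fixed $y$, the pair $(q^1,p^1)$ is a dominant-strategy mechanism for the first group, and it satisfies participation. Given $x_{-b}$, if buyer $b$'s lowest payment is negative, raise all her payments until it is zero. Incentives do not change. Participation still holds, because she has a free option of nonnegative value. The new payment is at least $(p_b^1)^+$. By independence, $\mathbb E\sum_b(p_b^1)^+\le\operatorname{DRev}(X)$. The same argument applies to $Y$.

*Step 2: second prices.* Let $\alpha_b:=\sum_j(x_{bj}-\max_{b'\ne b}x_{b'j})^+$, where an empty maximum is zero. Define $\beta_b$ from $y$ in the same way. Each $x_{bj}$ is at most the $j$-th summand of $\alpha_b$ plus the second-highest value for good $j$, taken to be zero if $n=1$. Each good is allocated at most once. Hence the last term of (14), summed over buyers, is at most $\sum_b\min\{\alpha_b,\beta_b\}$ plus the revenue of second-price auctions for all goods. That revenue has mean at most $\operatorname{DRev}(X)+\operatorname{DRev}(Y)$.

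*Step 3: entry fees.* Fix $y$. In return for the fee $\beta_b$, let buyer $b$ purchase each good of the first group for which she is the strictly highest bidder, at the highest competing bid. This mechanism is feasible and dominant-strategy incentive compatible. She pays the fee when $\alpha_b\ge\beta_b$. Hence
$$\mathbb E\sum_b\beta_b\mathbf 1\{\alpha_b\ge\beta_b\}\le\operatorname{DRev}(X).$$
Adding the symmetric inequality bounds $\mathbb E\sum_b\min\{\alpha_b,\beta_b\}$ by $\operatorname{DRev}(X)+\operatorname{DRev}(Y)$.

Summing (14) over buyers and applying the three steps gives the factor $3$. ∎
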